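\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\cD{\mathcal D}
\newcommand\cW{\mathcal W}
\newcommand\cZ{\mathcal Z}
\newcommand\hL{\widehat\Lambda}
\newcommand\hI{\widehat I}
\newcommand\form[1]{\langle #1\rangle}
\DeclareMathOperator\lw{lw}
\DeclareMathOperator\spn{span}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}

\begin{document}
\title[Growth rates of free groups and surface groups]{The first $\omega$ growth rates of free groups and the minimal growth rate of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge2$, we prove that the smallest accumulation point of the growth rates of the rank-$d$ free group is $d+\sqrt{d^2+2d-3}$. We find all the growth rates below this point and all the generating sets that realize them. We also compute the least growth rate for each prescribed number of generators, and deduce that the set of growth rates is not closed when $d\ge4$.

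By the same methods, we prove that the standard generating set of a closed orientable surface group of genus $g\ge2$ has minimal growth rate, and we identify all the minimizers. This solves a problem of de la Harpe.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a group generated by a finite set $T$, and let $B(j)=B_T(j)$ be the ball of radius $j$ about the identity in the word metric. We study the \emph{growth rate}
\[
e(G,T):=\lim_{j\to\infty}|B_T(j)|^{1/j},
\]
the set $\xi(G)$ of its values as $T$ varies, and $e(G):=\inf\xi(G)$.

Fujiwara and Sela \cite{FS} showed that $\xi(G)$ is well-ordered if $G$ is non-elementary and hyperbolic. For the free group $F_d$ of rank $d\ge2$, one may therefore ask for the $k$-th smallest growth rate $e_k(F_d)$. The value $e_1(F_d)=2d-1$ is classical \cite{dlH}. Fujiwara, Kim and Tanaka \cite{FKT} found $e_2(F_d)$ and $e_3(F_d)$ with their extremal generating sets, and they report that Nyberg-Brodda found $e_2(F_2)$ independently. Here we determine the whole sequence $(e_k(F_d))_{k\ge1}$ and its limit, as well as the minimal growth rate of orientable surface groups.

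We call $T$ \emph{reduced} if $T\cap T^{-1}=\varnothing$. Two generating sets are \emph{equivalent} if an automorphism of $G$ matches their balls of radius one. In the language of \cite{FKT}, this is essential equivalence up to automorphisms. In a torsion-free group, every generating set is equivalent to a reduced one.

\subsection{The first $\omega$ growth rates of free groups}
Fix a free basis $a_1,\dots,a_d$ of $F_d$. For coprime integers $1\le p<q$, put
\begin{gather*}
T_{p,q}:=\{a_1^p,a_1^q,a_2,\dots,a_d\},\qquad \alpha_d(p,q):=e(F_d,T_{p,q}),\\
D_{p,q}(x):=\bigl(x^{\lceil (p+q)/2\rceil}+x^{\lfloor (p+q)/2\rfloor+1}\bigr)\bigl(1+x+p(1-x)\bigr).
\end{gather*}
Put also $\Delta_d:=\{a_1,a_2,a_1a_2,a_3,\dots,a_d\}$ and
\[
\alpha_d(\infty):=d+\sqrt{d^2+2d-3}.
\]

\begin{thm}[The first $\omega$ growth rates]\label{thm:main}
Let $d\ge2$.
\begin{enumerate}
\item The smallest accumulation point of $\xi(F_d)$ is $\alpha_d(\infty)$, and
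\[
\{e_k(F_d)\mid k\ge2\}=\{\alpha_d(p,q)\mid 1\le p<q,\ \gcd(p,q)=1\}.
\]
\item The number $1/\alpha_d(p,q)$ is the unique root in $(0,1)$ of
\begin{equation}\label{eq:root}
2(d-1)x\bigl((1+x)^2-D_{p,q}(x)\bigr)=(1+x)(1-x)^2.
\end{equation}
\item The values $e_2(F_d),\dots,e_7(F_d)$ correspond, in this order, to
\[
(p,q)=(1,2),\ (1,3),\ (2,3),\ (1,4),\ (1,5),\ (3,4).
\]
\end{enumerate}
\end{thm}

Part (1) answers \cite[Question 7.1]{FKT} with the value predicted there. For $F_2$, the sequence is
\[
3,\quad 1+2\sqrt2,\quad 4,\quad 4.115\ldots,\quad 4.150\ldots,\quad\dots\ \nearrow\ 2+\sqrt5 .
\]

\begin{thm}[Equality conditions]\label{thm:eq}
A finite generating set $T$ of $F_d$ satisfies $e(F_d,T)<\alpha_d(\infty)$ if and only if it is equivalent to a free basis, to $\Delta_d$, or to some $T_{p,q}$.
\end{thm}

Since $e(F_d,\Delta_d)=\alpha_d(1,3)$ by \cite[Theorem 1.1]{FKT}, only the sets $T_{p,q}$ occur from $e_4(F_d)$ on.

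\subsection{Generating sets of given cardinality}
One step toward these theorems is the following sharp bound.

\begin{thm}\label{thm:card}
Let $T$ be a reduced generating set of $F_d$ with $n$ elements, where $d\ge2$. Then
\[
e(F_d,T)\ge d-1+\sqrt{d^2+4(d-1)(n-d)}.
\]
Equality holds if and only if $T$ is equivalent to
\[
\{a_1,a_1^2,\dots,a_1^{n-d+1},a_2,\dots,a_d\}.
\]
\end{thm}

For $F_2$ the minimum is $1+2\sqrt{n-1}$. This solves \cite[Problem 7.5]{FS}, restated as \cite[Question 7.4]{FKT}. The case $n=d+1$ is in \cite{FKT}, and a square-root dependence on $n$ also appears in Safin's product set estimate \cite{Safin}.

\begin{cor}\label{cor:closed}
For $d\ge2$, we have $2d+1\in\xi(F_d)$ if and only if $d\le3$. If $d\ge4$, then $\xi(F_d)$ is not closed in $\mathbb R$.
\end{cor}

This answers \cite[Question 7.2]{FKT}, and \cite[Question 7.3]{FKT} for $d\ge4$. We do not decide whether $\xi(F_2)$ and $\xi(F_3)$ are closed.

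\subsection{Surface groups}
Let $\Gamma_g$ be the fundamental group of the closed orientable surface of genus $g\ge2$. De la Harpe asked whether the standard generating set realizes $e(\Gamma_g)$ \cite[VII.16]{dlH}. The lower bound $4g-3$ of \cite[VII.15]{dlH} was raised to $4g-1-\frac2{2g-1}$ in \cite{FKT}. Los \cite{Los} proved that the standard set is optimal among those coming from planar presentations.

Call a generating set $T$ \emph{polygonal} if $|T|=2g$ and $\Gamma_g$ has a presentation $\form{T\mid w}$ whose presentation complex is a closed surface. The standard set is an example. Every polygonal set has the same Cayley graph, namely the $1$-skeleton of the tiling by $4g$-gons with $4g$ tiles at each vertex. Its growth rate $\lambda_g$ is the largest real root of
\begin{equation}\label{eq:lambdag}
(4g-1-\lambda)(1+\lambda+\dots+\lambda^{2g-1})=4g;
\end{equation}
see \cite[VI.A.8]{dlH} or \cite[Remark 6.2]{FKT}.

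\begin{thm}\label{thm:surface}
For every $g\ge2$, we have $e(\Gamma_g)=\lambda_g$. A reduced generating set attains this value if and only if it is polygonal.
\end{thm}

For instance, $e(\Gamma_2)=6.9798\ldots$, while the previous lower bound was $19/3$.

\subsection{Proof strategy and key propositions}
We replace a finite subset of $G$ by its span in $\Q G$, and replace this span by its leading words in the graded algebra of the augmentation filtration. Bounding growth through this graded algebra is an old idea; see \cite{Gri}. We keep track of the word length as well, so that the growth series is preserved exactly. A measure on words, constructed after Patterson \cite{Pat}, then gives Theorem~\ref{thm:card}.

That theorem reduces Theorem~\ref{thm:eq} to sets of $d+1$ elements. For these we use two tools from \cite{FKT}. A \emph{Magnus marking} is a generating set whose proper subsets are free bases of the subgroups they generate. The \emph{$Q$-function} is $Q_{G,T}:=1-1/P_{G,T}$, where $P_{G,T}(x):=\sum_{v\in G}x^{|v|_T}$.

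\begin{prop}\label{prop:magnus}
Let $t\ge2$, and let $W$ be a Magnus marking of $F_t$ with $t+1$ elements. If $t=2$, assume that $W$ is not equivalent to $\Delta_2$. Then, for $0\le x<1/e(F_t,W)$,
\[
Q_{F_t,W}(x)\ge\frac{2(t+1)x}{1+x}-\frac{4x^2}{(1+x)^2}.
\]
\end{prop}

For a finite connected graph $Y$, let $VY$ be its vertex set and $\beta(Y)$ its first Betti number. We prove Proposition~\ref{prop:magnus} by bounding $\beta(Y)$ in terms of $|VY|$ for subgraphs of the Cayley graph. The corresponding bound for surfaces is the main step toward Theorem~\ref{thm:surface}.

\begin{prop}\label{prop:dich}
If a generating set $T$ of $\Gamma_g$ has $2g$ elements and is not polygonal, then every finite connected subgraph $Y$ of its Cayley graph satisfies $|VY|\ge(4g-2)\beta(Y)$.
\end{prop}

\subsection{Organization of the paper}
Section~\ref{sec:series} computes $\alpha_d(p,q)$ and relates growth to Betti numbers of subgraphs. Section~\ref{sec:words} introduces leading words and proves Theorem~\ref{thm:card} and Corollary~\ref{cor:closed}. Section~\ref{sec:magnus} proves Proposition~\ref{prop:magnus} and Theorems~\ref{thm:main} and~\ref{thm:eq}. Section~\ref{sec:surface} treats surface groups, and Section~\ref{sec:que} lists what remains open.

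\section{Spherical growth series}\label{sec:series}
When $(G,T)$ is understood, we write $P$, $Q$, $\rho:=1/e(G,T)$ and $b_j:=|B(j)|$. We use the following standard facts.

\begin{lem}[{\cite[Lemma 2.1 and Corollary 2.3]{FKT}}]\label{lem:Q}
If $G$ is infinite, then $P$ has radius of convergence $\rho$, and $P(x)\to\infty$ as $x\nearrow\rho$.

If $G$ is a free product of at least two infinite groups $G_i$ with generating sets $T_i$, and $T=\bigsqcup T_i$, then $Q=\sum Q_{G_i,T_i}$ on $[0,\rho)$. Moreover, $\rho$ is the unique solution of $\sum Q_{G_i,T_i}(x)=1$ with $0<x<\min_i1/e(G_i,T_i)$.
\end{lem}

Note that $Q_{\Z,\{1,\dots,m\}}(x)=2mx/(1+(2m-1)x)$.

\begin{prop}\label{prop:cyclic}
Theorem~\ref{thm:main}(2) holds. We have $2d-1<\alpha_d(p,q)<\alpha_d(\infty)$, and $\alpha_d(p,q)\to\alpha_d(\infty)$ as $p+q\to\infty$. The six pairs in Theorem~\ref{thm:main}(3) give strictly increasing values, and all other pairs give larger ones.
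\end{prop}

\begin{proof}
The group $\Z$ with generators $p,q$ is the quotient of the standard $\Z^2$ by $v=(q,-p)$. The ball $A$ of radius $k$ in $\Z^2$ meets each coset of $\Z v$ in an interval, so its image has $|A|-|A\cap(A+v)|$ elements.

Take the sum and the difference of the two coordinates as new coordinates. Then $A$ consists of the integer points of $[-k,k]^2$ with coordinates of equal parity, and $v=(q-p,q+p)$. With $s:=\max(2k+1-p-q,0)$, this gives
\[
|A\cap(A+v)|=\lceil s(s+2p)/2\rceil .
\]
Let $k=h+i$ with $h=\lfloor(p+q)/2\rfloor$. The last number is zero for $i<0$. For $i\ge0$ it is $2i^2+2i+1+p(2i+1)$ if $p+q$ is even, and $2i^2+2pi$ if $p+q$ is odd. Summing the series, we obtain
\[
P_{\Z,\{p,q\}}(x)=\frac{(1+x)^2-D_{p,q}(x)}{(1-x)^2}.
\]
By Lemma~\ref{lem:Q}, $1/\alpha_d(p,q)$ is the point of $(0,1)$ at which the increasing function $\frac{2(d-1)x}{1+x}P_{\Z,\{p,q\}}(x)$ equals $1$. This is \eqref{eq:root}.

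Replacing $D_{p,q}$ by $0$ gives the root $1/\alpha_d(\infty)$. All the roots lie in $(0,1/3]$, since $e(F_d)\ge3$. On this interval $D_{p,q}$ is positive and tends uniformly to $0$ as $p+q\to\infty$. The upper bound and the limit follow.

On the same interval, the polynomials $D_{p,q}$ of the six pairs satisfy
\[
4x^2>2x^2(1+x)>2x^3(3-x)>4x^3>2x^3(1+x)>4x^4(2-x).
\]
Any other pair has $p+q\in\{2k+1,2k+2\}$ and $p\le k$ for some $k\ge3$. Hence
\[
D_{p,q}(x)\le2x^{k+1}\bigl(1+x+k(1-x)\bigr)\le D_{3,4}(x),
\]
and one of these inequalities is strict. Finally, $\alpha_d(1,2)=d-1+\sqrt{d^2+4d-4}>2d-1$.
\end{proof}

Now let $T$ be a reduced generating set of $G$ with $n$ elements. Fix a spanning tree of the Cayley graph in which all paths from the identity are geodesic. An edge $\{u,v\}$ outside the tree closes up a based loop of length $|u|+|v|+1$. Let $N_\ell$ be the number of these loops of length at most $\ell$. We have $N_1=N_2=0$.

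\begin{lem}[Counting loops]\label{lem:loops}
Let $j\ge0$ and $\kappa\ge1$ be integers.
\begin{enumerate}
\item $N_{2j+1}+N_{2j+2}=(2n-1)b_j+2-b_{j+1}$.
\item There is a finite connected subgraph $Y$ with $B(j)\subset VY$ and
\[
N_{2j+1}+\dots+N_{2j+\kappa}\le b_j+\kappa\beta(Y)-|VY|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
There are $b_j-1+N_{2j+1}$ edges with both ends in $B(j)$, and $b_{j+1}-1+N_{2j+2}$ edges with at least one end there. These numbers add up to $2nb_j$, which proves (1).

For (2), let $Y$ be the union of the tree on $B(j)$ and the loops of length at most $2j+\kappa$. Then $\beta(Y)=N_{2j+\kappa}$. A loop of length $2j+k$ has at most $\max(k-1,0)$ vertices outside $B(j)$. Thus $|VY|\le b_j+\sum_{k=1}^\kappa(N_{2j+\kappa}-N_{2j+k})$.
\end{proof}

\section{Leading words and proof of Theorem~\ref{thm:card}}\label{sec:words}
Let $G$ be $F_d$ or $\Gamma_g$, and in the second case put $d:=2g$. Let $\Lambda:=\Q G$, with augmentation ideal $I$, and set
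\[
R:=\bigoplus_{k\ge0}I^k/I^{k+1},\qquad H:=I/I^2=H_1(G;\Q).
\]
We write $\Q A$ for the span of $A\subset G$, and $[v]\in H$ for the class of $v\in G$.

We need some classical results. The group $G$ is residually torsion-free nilpotent \cite{Mag,Bau}. Hence it has a bi-invariant total order, and $\bigcap I^k=0$ by \cite{Jen}. For $F_d$, the algebra $R$ is the tensor algebra on $H$. For $\Gamma_g$, it is the tensor algebra modulo one nondegenerate skew-symmetric tensor $\Omega\in H\otimes H$ \cite{Lab,Qui}. In both cases $R$ is an enveloping algebra, and so a domain. The \emph{initial form} of $f\in I^k\setminus I^{k+1}$ is its class in $I^k/I^{k+1}$.

Choose an ordered basis $y_1,\dots,y_d$ of $H$. Order the words in these letters by length, and then lexicographically \emph{from the right}. For $F_d$, call every word \emph{normal}. For $\Gamma_g$, let $y_\sigma y_\tau$ be the least word occurring in $\Omega$, and call a word normal if it avoids $y_\sigma y_\tau$. Since $\sigma\ne\tau$, this word does not overlap itself. By the diamond lemma \cite{Ber}, the set $\cW$ of normal words is a basis of $R$, and every other word is a combination of larger normal words.

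The \emph{leading word} $\lw(f)$ of $0\ne f\in\Lambda$ is the least normal word in its initial form. We have $\lw(ff')=\lw(f)\lw(f')$ whenever the right side is normal. By Gaussian elimination, the set $\lw(V)$ of leading words of a finite-dimensional subspace $V$ has exactly $\dim V$ elements.

\subsection{A measure on words}
Let $T$ be a reduced generating set with $n$ elements, and put $\lambda:=e(G,T)$. Choose $t_1,\dots,t_d\in T$ such that the classes $y_i:=[t_i]$ form a basis of $H$. For $w\in\cW$, define
\[
\|w\|:=\min\{j\mid w\in\lw(\Q B(j))\}.
\]
Then $\sum_{w\in\cW}x^{\|w\|}=P(x)$, and $\|wu\|\le\|w\|+\|u\|$ if $wu$ is normal. Exactly $2n$ words have $\|w\|=1$. They include $y_i=\lw(t_i-1)$ and $y_i^2=\lw(t_i+t_i^{-1}-2)$. We call the other $2(n-d)$ \emph{extra}.

Fix a sequence $x_k\nearrow\rho$ and a nonprincipal ultrafilter. Taking limits along it, set
\[
\mu(E):=\lim_k\frac1{P(x_k)}\sum_{w\in E}x_k^{\|w\|}\qquad(E\subset\cW).
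\]
This is a finitely additive probability measure. It vanishes on finite sets by Lemma~\ref{lem:Q}, and
\begin{equation}\label{eq:conf}
\mu(Eu)\ge\lambda^{-\|u\|}\mu(E)\qquad\text{if }Eu\subset\cW.
\end{equation}
Let $\cW_u$ be the set of normal words ending in $u$, and let $\mu_i:=\mu(\cW_{y_i})$. Then $\sum\mu_i=1$. Let $\epsilon_u$ be the measure of $\{w\mid wu\notin\cW\}$. It equals $\mu_\sigma$ if $G=\Gamma_g$ and $u$ begins with $y_\tau$, and it is zero otherwise.

Let $M$ consist of all the words $y_i,y_i^2$ and any chosen set of extra words. Let $M_i$ be the set of its members ending in $y_i$. For $v\in M$ of length at least two, write $v=v^\circ u$, where $u$ is the longest proper suffix of $v$ in $M$. We call $u$ the \emph{parent} of $v$.

\begin{lem}\label{lem:measure}
For each $i$,
\[
(\lambda+1)\mu_i\ge2+\sum_{v\in M_i\text{ extra}}\bigl(1-\mu(\cW_{v^\circ})\bigr)-\sum_{u\in M_i}\epsilon_u.
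\]
\end{lem}

\begin{proof}
For $u\in M$, let $E_u$ be the set of $w$ such that $wu$ is normal and has $u$ as its longest suffix in $M$. If $wu$ is normal and $w\notin E_u$, then $w\in\cW_{v^\circ}$ for some $v$ with parent $u$. The sets $E_uu$ are disjoint. Therefore \eqref{eq:conf} gives
\[
\lambda\mu_i\ge\sum_{u\in M_i}\lambda\mu(E_uu)\ge\sum_{u\in M_i}\mu(E_u)\ge\sum_{u\in M_i}(1-\epsilon_u)-\sum_{v\in M_i\setminus\{y_i\}}\mu(\cW_{v^\circ}).
\]
The term $v=y_i^2$ of the last sum is $\mu_i$.
\end{proof}

\subsection{Free groups}
\begin{proof}[Proof of Theorem~\ref{thm:card}]
Let $M$ contain all the extra words. Lemma~\ref{lem:measure} gives $\mu_i\ge2/(\lambda+1)$ for all $i$. So if $v^\circ$ ends in $y_j$, then
\begin{equation}\label{eq:extra}
1-\mu(\cW_{v^\circ})\ge\sum_{i\ne j}\mu_i\ge\frac{2(d-1)}{\lambda+1}.
\end{equation}
Summing Lemma~\ref{lem:measure} over $i$, we obtain
\[
\lambda+1\ge2d+\frac{4(n-d)(d-1)}{\lambda+1},
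\]
which is the required bound.

Put $m:=n-d+1$. By Lemma~\ref{lem:Q}, the growth rate of the set displayed in the theorem solves $\frac{2m}{\lambda+2m-1}+\frac{2(d-1)}{\lambda+1}=1$, and so attains the bound.

Conversely, suppose that $T$ attains it. If $n=d$, then $T$ is a free basis, so let $n>d$. All the inequalities in \eqref{eq:extra} and in the proof of Lemma~\ref{lem:measure} are equalities.

\medskip\noindent\textbf{Step 1.} \emph{The extra words.}
Let $v$ be extra, with $v^\circ$ ending in $y_j$. Every $\cW_u$ has positive measure by \eqref{eq:conf}, so equality in \eqref{eq:extra} forces $v^\circ=y_j$. It also forces $\mu_i=2/(\lambda+1)$ for $i\ne j$. By Lemma~\ref{lem:measure}, all extra words then end in $y_j$. Thus $j$ does not depend on $v$, say $j=1$. By induction on length, the extra words are $y_1^3,\dots,y_1^{2m}$.

\medskip\noindent\textbf{Step 2.} \emph{We have $\lw(\Q B(2))=(M\cup\{1\})^2$.}
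We know that $\mu(E_uu)=\lambda^{-1}\mu(E_u)$. Applying \eqref{eq:conf} to $E\subset E_u$ and to $E_u\setminus E$ shows that $\mu(Eu)=\lambda^{-1}\mu(E)$.

Factor a nonempty word as $w=u_1\cdots u_k$, where $u_i$ is the longest suffix of $u_1\cdots u_i$ in $M$. Let $y$ be a letter other than the first letter of $w$. Since $M$ consists of powers of letters, $\cW_yu_1\cdots u_{i-1}\subset E_{u_i}$ for all $i$. Hence
\[
\lambda^{-k}\mu(\cW_y)=\mu(\cW_yw)\ge\lambda^{-\|w\|}\mu(\cW_y).
\]
Thus $k\le\|w\|$, which proves the assertion.

\medskip\noindent\textbf{Step 3.} \emph{Recovering $T$.}
Let $\phi:F_d\to\Q$ be the homomorphism with $\phi(t_1)=1$ and $\phi(t_i)=0$ for $i\ge2$. The ring map $\Lambda\to\Q[[X]]$ given by $v\mapsto\exp(\phi(v)X)$ sends an element with leading word $y_1^k$ to a series of order exactly $k$. So $\phi$ takes at least $2m+1$ values on $B(1)$. It vanishes on $S:=\{1,t_2^{\pm1},\dots,t_d^{\pm1}\}$, and $|B(1)\setminus S|=2m$. Therefore
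\[
B(1)\setminus S=\{s_1^{\pm1},\dots,s_m^{\pm1}\},\qquad 0<\phi(s_1)<\dots<\phi(s_m).
\]

The leading words of the span of $B(1)S\cup SB(1)$ include all of $(M\cup\{1\})^2$, except possibly $y_1^{2m+1},\dots,y_1^{4m}$. By Step 2, at most $2m$ elements of $B(2)$ have $|\phi|>\phi(s_m)$. These must be the elements $(s_ms_i)^{\pm1}$, whence $s_is_m=s_ms_i$ for all $i$.

It follows that the $s_i$ generate a cyclic group $\form a$ containing $t_1$, and that $a,t_2,\dots,t_d$ is a free basis. Leading words of elements of $\Q\form a$ are powers of $y_1$, so $|B(2)\cap\form a|\le4m+1$. A set $A$ of $2m+1$ integers with $|A+A|\le4m+1$ is an arithmetic progression. Hence $B(1)\cap\form a=\{a^{-m},\dots,a^m\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
The extremal sets with $n=5$ have growth rates $5$ in $F_2$ and $7$ in $F_3$. Let $d\ge4$ and let $T$ be reduced. If $|T|\ge d+2$, then
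\[
e(F_d,T)\ge d-1+\sqrt{d^2+8d-8}>2d+1.
\]
If $|T|=d+1$, then geodesic words avoid a fixed nontrivial relator, so $e(F_d,T)<2d+1$. If $|T|=d$, the rate is $2d-1$. Thus $2d+1\notin\xi(F_d)$. On the other hand, $2d+1$ is an accumulation point of $\xi(F_d)$ by \cite{Shu}; see \cite[Section 7]{FKT}.
\end{proof}

\subsection{Surface groups with many generators}
\begin{prop}\label{prop:many}
If a reduced generating set $T$ of $\Gamma_g$ has more than $2g$ elements, then $e(\Gamma_g,T)\ge4g-1$.
\end{prop}

\begin{proof}
Suppose that $\lambda+1<2d$, and let $\bar\mu:=\max\mu_i$. With no extra words in $M$, Lemma~\ref{lem:measure} gives $\mu_i\ge1/d$ for $i\ne\tau$, and $\mu_\tau\ge(1-\bar\mu)/d$. Hence $1-\bar\mu\ge(d-1-\bar\mu)/d$, so $\bar\mu\le1/(d-1)\le1/3$. Now put two extra words in $M$ and sum the lemma over $i$. We get
\[
\lambda+1\ge2d+2(1-\bar\mu)-4\bar\mu\ge2d,
\]
a contradiction.
\end{proof}

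\section{Magnus markings and proof of Theorems~\ref{thm:main} and~\ref{thm:eq}}\label{sec:magnus}
\subsection{Cycles in the Cayley graph}\label{sec:cycles}
Let $T=\{t_1,\dots,t_n\}$ be a reduced generating set of $G$, where either $G=F_2$ and $n=3$, or $G=\Gamma_g$ and $n=2g$. The rational $1$-cycles of the Cayley graph form the left module
\[
\cZ:=\Bigl\{(\zeta_1,\dots,\zeta_n)\in\Lambda^n\Bigm|\sum\zeta_i(t_i-1)=0\Bigr\}.
\]
Here the coefficient of $v$ in $\zeta_i$ is the weight of the edge from $v$ to $vt_i$.

Fix a bi-invariant order on $G$. The formal series on $G$ with rational coefficients and well-ordered support form the Malcev--Neumann division ring $\cD\supset\Lambda$ \cite{Neu}. Write $\min f$ for the least element of the support of $f\ne0$. Then $\min(ff')=\min f\min f'$.

Compare $0\to\cZ\to\Lambda^n\to I\to0$ with the resolution of $I$ given by the standard presentation of $G$. Schanuel's lemma yields $\cZ\oplus\Lambda^d\cong\Lambda^{d+1}$, so $\cD\otimes_\Lambda\cZ$ has dimension one. Thus \emph{any two nonzero cycles are left $\cD$-multiples of each other}.

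For $z=(\zeta_i)\in\cD^n$, define
\[
U(z):=\spn_\Q\{\zeta_i,\ \zeta_it_i\mid 1\le i\le n\},\qquad L(z):=\{\min u\mid0\ne u\in U(z)\}.
\]
Then $|L(z)|=\dim U(z)$. For $0\ne\eta\in\cD$, we have $U(\eta z)=\eta U(z)$ and $L(\eta z)=(\min\eta)L(z)$. If $\zeta_i\ne0$, then $L(z)$ contains $v_i:=\min\zeta_i$ and $v_it_i$.

The \emph{Whitehead graph} of a cyclic word has vertex set $T\cup T^{-1}$, with an edge from $s^{-1}$ to $s'$ for each pair $ss'$ of consecutive letters.

\begin{lem}\label{lem:cycles}
Let $z$ be a nonzero cycle.
\begin{enumerate}
\item For every finite connected subgraph $Y$, there is $C\subset G$ with $|C|=\beta(Y)$ and $C\,L(z)\subset VY$.
\item If $z$ is an embedded loop whose label has a Whitehead graph with $c$ components, then $\dim U(z)=2n-c$.
\end{enumerate}
\end{lem}

\begin{proof}
The cycles in $Y$ are the $\eta z$, with $\eta$ ranging over a $\Q$-subspace of $\cD$ of dimension $\beta(Y)$. For these $\eta$ we have $U(\eta z)\subset\Q VY$. The set $C$ of the elements $\min\eta$ satisfies (1).

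For (2), let $\theta$ be a rational-valued function on $T\cup T^{-1}$. Suppose that the loop enters a vertex by $s$ and leaves it by $s'$. The coefficient of that vertex in $\sum_i(\theta(t_i)\zeta_i-\theta(t_i^{-1})\zeta_it_i)$ is $\theta(s')-\theta(s^{-1})$. So this sum vanishes exactly when $\theta$ is constant on components.
\end{proof}

\subsection{The rank-two estimate}
\begin{lem}\label{lem:ranktwo}
Let $W$ be a three-element Magnus marking of $F_2$ that is not equivalent to $\Delta_2$. If $j\ge1$ and $Y$ is a finite connected subgraph with $B(j)\subset VY$, then
\[
|VY|\ge2\beta(Y)+b_{j-1}+2.
\]
\end{lem}

\begin{proof}
Let $z$ be an embedded loop, with label $w$. All three generators occur in $w$, so each component of its Whitehead graph has at least two vertices.

Suppose that there are three components. They form a perfect matching of $W\cup W^{-1}$, and inversion gives a second one. The word $w$ follows the two matchings alternately and visits all six vertices. So their union is a hexagon, and $w$ is a power of a word $s_1s_2s_3$ involving each generator once. Then $s_1s_2s_3=1$, and $W$ is equivalent to $\Delta_2$, contrary to assumption. By Lemma~\ref{lem:cycles}(2), the set $L:=L(z)$ therefore has at least four elements.

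The space $\Q L\cap I$ has dimension at least three. It contains the elements $v_i(t_i-1)$, so it maps onto $H$. It also contains some $0\ne f\in I^2$. Let $a,b\in W$ have independent classes in $H$. Choose an ordered basis $y_1<y_2$ of $H$ such that $y_2$ is proportional to neither $[a]$ nor $[b]$, and such that the initial form of $f$ is not in $Ry_2$. At most three lines are excluded for $y_2$.

With this basis, $y_2\in\lw(\Q L)$, and $\lw(f)$ has length at least two and ends in $y_1$. Up to scalars, $[a]=y_1+cy_2$ and $[b]=y_1+c'y_2$ with $c\ne c'$. Taking combinations of $a+a^{-1}-2$ and $b+b^{-1}-2$, we see that $\lw(\Q B(1))$ contains $y_1y_1$ and $y_2y_1$. One of these two words, say $s$, is not a suffix of $\lw(f)$.

Take $C$ as in Lemma~\ref{lem:cycles}(1). Then $\lw(\Q VY)$ contains the four sets
\[
\lw(\Q C)\,y_2,\qquad\lw(\Q C)\lw(f),\qquad\lw(\Q B(j-1))\,s,\qquad\{1,y_1\}.
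\]
Their last two letters show that they are disjoint, and the lemma follows.
\end{proof}

\subsection{Completion of the proofs}
\begin{proof}[Proof of Proposition~\ref{prop:magnus}]
For $0\le x<\rho$, put
\[
\delta:=\frac{2(t+1)x}{1+x}-Q,\qquad K:=\sum_{j\ge0}(N_{2j+1}+N_{2j+2})x^j.
\]
We must show that $\delta\le4x^2/(1+x)^2$. Since $\sum b_jx^j=P/(1-x)$, Lemma~\ref{lem:loops}(1) gives
\begin{equation}\label{eq:K}
x(1-x)K=(1+x)P\delta.
\end{equation}

Suppose first that $t=2$. Lemma~\ref{lem:loops}(2) with $\kappa=2$ and Lemma~\ref{lem:ranktwo} give $N_{2j+1}+N_{2j+2}\le b_j-b_{j-1}-2$ for $j\ge1$. Hence $K\le P-\frac{1+x}{1-x}$. By \eqref{eq:K},
\[
\delta\le x\Bigl(Q-\frac{2x}{1+x}\Bigr)=x\Bigl(\frac{4x}{1+x}-\delta\Bigr),
\]
as required.

Now let $t\ge3$. As in \cite[Section 3]{FKT}, removing all edges with one label leaves a forest. So each label occurs at least $\beta(Y)$ times in a finite connected subgraph $Y$, and $|VY|\ge t\beta(Y)+1$. Lemma~\ref{lem:loops}(2) with $\kappa=t$ gives
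\[
N_{2j+1}+N_{2j+2}+(t-2)N_{2j+3}\le b_j-1.
\]
Since $(1+x)\sum_jN_{2j+3}x^j\ge K$, we obtain $\frac{t-1+x}{1+x}K\le\frac{P-1}{1-x}$. By \eqref{eq:K}, $(t-1+x)\delta\le xQ$. Therefore
\[
\delta\le\frac{2(t+1)x^2}{(1+x)(t-1+2x)}\le\frac{4x^2}{(1+x)^2},
\]
where the last inequality follows from $(t-3)(1-x)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:eq}]
The sets listed in Theorem~\ref{thm:eq} have growth rates below $\alpha_d(\infty)$, by Proposition~\ref{prop:cyclic} and the equality $e(F_d,\Delta_d)=\alpha_d(1,3)$.

Conversely, let $T$ be reduced with $e(F_d,T)<\alpha_d(\infty)$. For $d\ge2$ we have $d-1+\sqrt{d^2+8d-8}>\alpha_d(\infty)$, since squaring twice reduces this to $9(d-1)>d+3$. Theorem~\ref{thm:card} then gives $|T|\le d+1$. If $|T|=d$, then $T$ is a free basis.

Let $|T|=d+1$. Following \cite[Section 3]{FKT}, take a minimal subset $W\subset T$ that is not a free basis of $\form W$, and let $t<|W|$ be the rank of $\form W$. The free product of $\form W$ with the free group on $T\setminus W$ is free of rank at most $d$ and maps onto $F_d$. So this map is an isomorphism, and $|W|=t+1$. By minimality, $W$ is a Magnus marking of $\form W$.

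If $t=1$, then $T$ is equivalent to some $T_{p,q}$. If $t=2$ and $W$ is equivalent to $\Delta_2$, then $T$ is equivalent to $\Delta_d$. In all other cases, Proposition~\ref{prop:magnus} and Lemma~\ref{lem:Q} give
\[
1>Q_{F_d,T}(x)\ge\frac{2(d+1)x}{1+x}-\frac{4x^2}{(1+x)^2}\qquad(0\le x<\rho).
\]
The right side equals $1$ at $x=1/\alpha_d(\infty)<\rho$, a contradiction. This proves Theorem~\ref{thm:eq}. Together with Proposition~\ref{prop:cyclic}, it implies Theorem~\ref{thm:main}.
\end{proof}

\section{Proof of Theorem~\ref{thm:surface}}\label{sec:surface}
In this section $G=\Gamma_g$ and $d=2g\ge4$.

\subsection{The completed group algebra}
For any basis $y_1,\dots,y_d$ of $H$, write $\Omega=\sum y_i^*y_i$. The $y_i^*$ form another basis, and $\sum y_iy_i^*=-\Omega$. In the tensor algebra, an element of the ideal $(\Omega)$ is the sum of an element of $(\Omega)H$ and a left multiple of $\Omega$. Hence, in $R$,
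\begin{equation}\label{eq:syz}
\sum f_iy_i=0\iff\text{there is $h\in R$ with $f_i=hy_i^*$ for all $i$.}
\end{equation}

Let $\hL:=\varprojlim\Lambda/I^k$, with augmentation ideal $\hI$. This is a domain containing $\Lambda$, and its graded algebra is $R$. We write $\bar f\in H$ for the linear term of $f\in\hI$. Elements of $\hL$ are \emph{left independent} if they satisfy no nontrivial relation with left coefficients in $\hL$.

\begin{lem}\label{lem:div}
Let $\ell,p\in\hI$ with $\bar\ell\ne0$.
\begin{enumerate}
\item If $\bar\ell$ and $\bar p$ are linearly independent, then $\ell$ and $p$ are left independent.
\item If $fp\in\hL\ell$ for some $0\ne f\in\hL$, then $p\in\hL\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply \eqref{eq:syz} to the lowest terms of a relation, using a basis that begins with $\bar\ell,\bar p$. The third coefficient is zero, so $h=0$.

We first prove (2) for homogeneous elements of $R$, by induction on $\deg p\ge1$. Take a basis with $y_1=\ell$, and write $p=\sum p_iy_i$. By \eqref{eq:syz}, $fp_i=hy_i^*$ for $i\ge2$. If $h=0$, then $p=p_1y_1$. If $h\ne0$, then $hy_2^*$ and $hy_3^*$ are linearly independent, so the $p_i$ have positive degree. By induction, $p_i=q_iy_i^*$ for $i\ge2$. Since $fq_i=h$, the $q_i$ have a common value $q$. Thus $p=(p_1-qy_1^*)y_1$.

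In $\hL$, the homogeneous case lets us cancel the initial form of $p$ by a left multiple of $\ell$. We repeat this and pass to the limit.
\end{proof}

From now on, $T=\{t_1,\dots,t_d\}$ generates $G$, and $y_i:=[t_i]$. We use the notation of Section~\ref{sec:cycles}.

Choose $\zeta_i\in I$ with $\bar\zeta_i=y_i^*$. Then $\sum\zeta_i(t_i-1)$ lies in $I^3=\sum I^2(t_i-1)$. After changing the $\zeta_i$ by elements of $I^2$, we get a cycle $z_0=(\zeta_i)$. By \eqref{eq:syz} and successive approximation,
\begin{equation}\label{eq:gen}
\cZ\subset\hL z_0.
\end{equation}
The space $U:=U(z_0)$ is spanned by the $\zeta_i$ and the $w_i:=\zeta_i(t_i-1)$, where $\sum w_i=0$. Their initial forms are $y_i^*$ and $y_i^*y_i$. By \eqref{eq:syz}, the only linear relation among these forms is $\sum y_i^*y_i=0$. Consequently,
\[
\dim U=2d-1,\qquad\dim\spn\{w_i\}=d-1,\qquad U\cap I^3=0.
\]

Let $\phi$ be a linear functional on $H$ with $\phi(y_i)\ne0$ for all $i$. For a subspace $V\subset\hI$, put $V_\phi:=\{v\in V\mid\phi(\bar v)=0\}$. Note that $\dim U_\phi=2d-2$.

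\begin{lem}\label{lem:pres}
The multiplication map $\hL\otimes_\Q U_\phi\to\hI_\phi$ is onto. Its kernel is $\hL r$ for an element $r$ with
\[
r\equiv-\sum\phi(y_i)^{-1}(t_i-1)\otimes w_i\pmod{\hI^2\otimes U_\phi}.
\]
\end{lem}

\begin{proof}
Filter $U_\phi$ by the powers of $I$. The associated graded map is
\[
R\otimes\bigl(\ker\phi\oplus\spn\{y_i^*y_i\}\bigr)\longrightarrow\ker\phi\oplus R_{\ge2}.
\]
If $\phi(y)=1$, then $y_i^*y_i\equiv\phi(y_i)y_i^*y$ modulo $H\ker\phi$. So the image contains $R_2$, and the graded map is onto.

Write an element of its kernel as $\sum p_i\otimes y_i-\sum f_i\otimes y_i^*y_i$, where $\sum\phi(y_i)p_i=0$. By \eqref{eq:syz}, $p_i=(f_i+h)y_i^*$ for some $h$. Adding $h$ to every $f_i$ does not change the element, so we may assume that $p_i=f_iy_i^*$. Now \eqref{eq:syz} for the basis $(y_i^*)$ gives $\phi(y_i)f_i=h'y_i$ for some $h'$. Thus the graded kernel is generated by
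\[
\sum\phi(y_i)^{-1}\bigl(y_iy_i^*\otimes y_i-y_i\otimes y_i^*y_i\bigr).
\]
Both filtered modules are complete. Successive approximation shows that the original map is onto, that this generator lifts to an element $r$ of the kernel, and that $r$ generates the kernel.
\end{proof}

\subsection{Rigidity in the presence of a dense subgraph}
Throughout this subsection we assume that some finite connected subgraph $Y$ satisfies
\begin{equation}\label{eq:dense}
|VY|<(2d-2)\beta(Y).
\end{equation}
Our aim is to show that $T$ is polygonal.

Put $L:=L(z_0)$ and $U':=\Q L\cap I$. Then $\dim U'=2d-2$. Since $U'$ contains the elements $v_i(t_i-1)$, it maps onto $H$. We first observe:
\begin{itemize}
\item[($*$)] For any $u'\in U'$ and $u_1,\dots,u_{2d-3}\in U$, there is a nontrivial relation $fu'=\sum f_ku_k$ with $f\in\Lambda$, $f_k\in\hL$ and $f_kz_0\in\cZ$.
\end{itemize}
Indeed, let $Z$ be the space of $h\in\hL$ such that $hz_0$ is a cycle in $Y$. By \eqref{eq:gen}, $\dim Z=\beta(Y)$. With $C$ as in Lemma~\ref{lem:cycles}(1), the expression $fu'-\sum f_ku_k$ defines a linear map $\Q C\oplus Z^{2d-3}\to\Q VY$. It has a nonzero kernel by \eqref{eq:dense}.

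\begin{lem}\label{lem:gamma}
There is $\gamma\in1+\hI$ with $U'\subset\gamma U$. Moreover, $f\gamma z_0\in\cZ$ for some $0\ne f\in\Lambda$.
\end{lem}

\begin{proof}
Fix $\phi$ and $r$ as in Lemma~\ref{lem:pres}. Extend each linear functional $\psi$ on $U_\phi$ to a left $\hL$-linear map $\hL\otimes U_\phi\to\hL$. Then $\psi(r)\in\hI$ and
\[
\overline{\psi(r)}=-\sum\phi(y_i)^{-1}\psi(w_i)\,y_i.
\]
The map $\psi\mapsto\overline{\psi(r)}$ has rank $d-1\ge3$. Call $\psi$ \emph{good} if $\overline{\psi(r)}\ne0$. For good $\psi$, any basis of $\ker\psi$ is left independent, since $\psi(hr)=0$ implies $h=0$. Any two elements of $U_\phi$ are killed by some good $\psi$. So they are left independent as soon as they are linearly independent.

\medskip\noindent\textbf{Step 1.} \emph{A single element.}
Let $u'\in U'_\phi$, and lift it to $\tilde u\in\hL\otimes U_\phi$. Define $u\in U_\phi$ by $\tilde u\equiv1\otimes u$ modulo $\hI\otimes U_\phi$. This does not depend on the lift, and $u'\mapsto u$ is linear.

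Let $\psi$ be good with $\psi(u)=0$, and apply ($*$) to a basis of $\ker\psi$. Left independence gives $f\ne0$. Since $f\tilde u-\sum f_k\otimes u_k\in\hL r$, we have $f\psi(\tilde u)\in\hL\psi(r)$. Also $\psi(\tilde u)\in\hI$. By Lemma~\ref{lem:div}(2),
\[
\psi(\tilde u)=q_\psi\,\psi(r)\qquad\text{for some }q_\psi\in\hL.
\]
If $\psi_1,\psi_2$ are two such functionals and $\overline{\psi_1(r)},\overline{\psi_2(r)}$ are linearly independent, then Lemma~\ref{lem:div}(1) gives $q_{\psi_1}=q_{\psi_1+\psi_2}=q_{\psi_2}$. The map $\psi\mapsto\overline{\psi(r)}$ has rank at least two on the annihilator of $u$. So any two good functionals there can be compared with a third, and $q_\psi$ is a constant $q$.

These good functionals span the annihilator of $u$, which therefore kills $\tilde u-qr$. Thus $\tilde u-qr=\gamma\otimes u$ and $u'=\gamma u$ for some $\gamma\in1+\hI$. In particular, $u'\mapsto u$ is injective.

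\medskip\noindent\textbf{Step 2.} \emph{The factor $\gamma$ is constant.}
If $u_1',u_2'\in U'_\phi$ are linearly independent, then their images $u_1,u_2$ are left independent. Comparing with $u_1'+u_2'$ shows that they have the same factor. So a single $\gamma_\phi$ serves for all of $U'_\phi$.

Since $\dim U'>d$, there is $0\ne u'\in U'\cap I^2$, and it belongs to every $U'_\phi$. The element $\gamma_\phi^{-1}u'\in U$ is congruent to $u'$ modulo $I^3$. As $U\cap I^3=0$, it does not depend on $\phi$, and hence neither does $\gamma:=\gamma_\phi$. The spaces $U'_\phi$ span $U'$, so $U'\subset\gamma U$.

\medskip\noindent\textbf{Step 3.} \emph{The last assertion.}
Take $0\ne u'=\gamma u\in U'_\phi$ and a good $\psi$ that kills $u$. Apply ($*$) to a basis of $\ker\psi$ with $u_1=u$. Left independence gives $f\ne0$ and $f_1=f\gamma$.
\end{proof}

Next we return from the completion to finite sums.

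\begin{lem}\label{lem:finite}
There is a cycle $z$ with $U'\subset U(z)$ and $\cZ=\Lambda z$.
\end{lem}

\begin{proof}
We use the following criterion twice. \emph{Let $\eta\in\cD$. Suppose that for two indices $i$ there are $s_i\in G$ and $0\ne p_i\in\Q\form{t_i}$ with $\eta s_ip_i\in\Lambda$. Then $\eta\in\Lambda$.} Indeed, $p_i^{-1}$ is supported on $\form{t_i}$, so the support of $\eta$ is covered by finitely many sets $v\form{t_i}s_i^{-1}$. Two such sets with different indices share at most one element, because the $y_i$ are linearly independent.

Let $z_1:=f\gamma z_0\in\cZ$ be as in Lemma~\ref{lem:gamma}. Then $fU'\subset f\gamma U=U(z_1)$, an inclusion of subspaces of $\Lambda$. Now work in $\cD$, and put $z=(\zeta_i'):=f^{-1}z_1$. We can write $U(z)=U'\oplus\Q u_0$. Define $c_i,c_i'\in\Q$ by
\[
\zeta_i'\equiv c_iu_0,\qquad\zeta_i't_i\equiv c_i'u_0\pmod{U'}.
\]
Then $u_0(c_it_i-c_i')\in\Lambda$ for all $i$.

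Suppose that $c_i=c_i'=0$ for all $i$ other than some $j$. By dimension, $U'$ is then the span of the $\zeta_i'$ and $\zeta_i't_i$ with $i\ne j$. Multiplying by $f$ in $\cD$ and cancelling $f$ in $\hL$, we find that
\[
U'=\gamma\spn\{\zeta_i,\ \zeta_it_i\mid i\ne j\}.
\]
This space does not map onto $H$, a contradiction. So the criterion applies to $u_0$. Hence $U(z)\subset\Lambda$, and $z$ is a cycle.

Any cycle has the form $\eta z$ with $\eta\in\cD$. Then $\eta U'\subset U(\eta z)\subset\Lambda$, so $\eta v_i(t_i-1)\in\Lambda$ for all $i$. The criterion gives $\eta\in\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dich}]
Assume \eqref{eq:dense}, and take $z$ from Lemma~\ref{lem:finite}. Since $z\in\cD z_0$, we have $L(z)=cL$ for some $c\in G$. Since $U'\subset U(z)$, the set $cL$ contains all of $L$ except possibly $\max L$. If $c\ne1$, then every coset $\form cv$ that meets $L$ contains a point of $L\setminus cL$. So $L$ lies in a single coset, which is impossible because $U'$ maps onto $H$. Hence $L(z)=L$, and
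\[
U(z)=U'\oplus\Q u_0\qquad\text{with }\min u_0=\max L.
\]

Let $X$ be the graph formed by the edges on which $z$ is nonzero. Its vertex set is the union of the supports of the elements of $U(z)$. So $L$ consists of the $2d-1$ least vertices of $X$. Each vertex of $X$ defines a functional on $U(z)$, by taking its coefficient. We have shown:
\begin{itemize}
\item[(a)] the functionals of the $2d-1$ least vertices are linearly independent;
\item[(b)] the functionals of all other vertices are proportional, since they vanish on the hyperplane $U'$.
\end{itemize}

As $G$ is ordered, the units of $\Lambda$ are scalar multiples of group elements. So a generator of $\cZ$ is unique up to scaling and left translation, and these operations preserve (a) and (b). The assumption \eqref{eq:dense} does not involve the order. Hence (a) also holds for $z$ with respect to the reversed order. In particular, the two greatest vertices of $X$ have independent functionals. By (b), $X$ has at most $2d$ vertices.

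The graph $X$ contains an embedded loop, whose label $w$ has length at most $2d$. As a cycle, this loop is a $\cD$-multiple of $z_0$. By Lemma~\ref{lem:cycles}(2), the Whitehead graph of $w$ is connected, so every $t_i$ occurs in $w$. All exponent sums of $w$ vanish, because the $y_i$ are independent. Thus each of the $2d$ letters $t_i^{\pm1}$ occurs exactly once, and the Whitehead graph is a circle.

The presentation complex of $\form{T\mid w}$ is therefore a closed orientable surface of Euler characteristic $2-2g$. Since $\Gamma_g$ is Hopfian, the surjection $\form{T\mid w}\to\Gamma_g$ is an isomorphism. So $T$ is polygonal.
\end{proof}

\subsection{The growth estimate}
\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Let $T$ be reduced and not polygonal, and put $\lambda:=e(\Gamma_g,T)$ and $q:=4g-1$. We must show that $\lambda>\lambda_g$. By \eqref{eq:lambdag}, $\lambda_g<q$. So Proposition~\ref{prop:many} lets us assume that $|T|=2g$.

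Apply Lemma~\ref{lem:loops} with $\kappa=4g-2$. By Proposition~\ref{prop:dich},
\[
\sum_{k=0}^{2g-2}(qb_{j+k}-b_{j+k+1})\le b_j\qquad(j\ge0).
\]
Multiply by $x^j$, sum over $j$, and divide by $\sum b_jx^j$, which tends to infinity as $x\nearrow1/\lambda$. In the limit,
\[
F(\lambda):=(q-\lambda)(1+\lambda+\dots+\lambda^{2g-2})\le1.
\]
In particular, $\lambda\ge q-1$.

For $0\le k\le2g-2$, the function $(q-s)s^k$ decreases on $[q-1,q]$, and hence so does $F$. If $\lambda\le\lambda_g$, then $F(\lambda_g)\le1$, and \eqref{eq:lambdag} gives
\[
4g=(q-\lambda_g)+\lambda_gF(\lambda_g)\le q=4g-1.
\]
This contradiction completes the proof.
\end{proof}

\section{Questions}\label{sec:que}
The value $\alpha_d(\infty)$ is attained by $\{a_1,a_1a_2a_1^{-1},a_2,\dots,a_d\}$ \cite[Section 7]{FKT}. Theorem~\ref{thm:eq} does not classify the generating sets at this value.

\begin{que}
Which generating sets of $F_d$ have growth rate $\alpha_d(\infty)$? What is the second accumulation point of $\xi(F_d)$?
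\end{que}

The proof of Corollary~\ref{cor:closed} uses that $2d+1$ separates the growth rates of sets with $d+1$ elements from those of larger sets. This fails in ranks two and three.

\begin{que}
Are $\xi(F_2)$ and $\xi(F_3)$ closed?
\end{que}

Section~\ref{sec:surface} relies on the symplectic tensor $\Omega$, and so on orientability.

\begin{que}
Does the analogue of Theorem~\ref{thm:surface} hold for closed non-orientable hyperbolic surfaces?
\end{que}

\end{document}
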